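\documentclass[10pt]{amsart}
\usepackage[left=2.8cm, right=2.8cm, top=2.2cm, bottom=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[hidelinks]{hyperref}

\newtheorem{mythm}{Theorem}[section]
\newtheorem{mylem}[mythm]{Lemma}
\newtheorem{myprop}[mythm]{Proposition}
\newtheorem{mycor}[mythm]{Corollary}
\theoremstyle{remark}
\newtheorem{myrem}[mythm]{Remark}
\newtheorem{mypara}[mythm]{}
\numberwithin{equation}{mythm}

\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathscr{G}}
\newcommand{\cS}{\mathscr{S}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\geo}{\mathrm{geo}}
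\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Spec}{Spec}

\title[Parabolicity of Inertia over $p$-adic Varieties]{Sen Operators and the Parabolicity of Inertia over $p$-adic Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a $p$-adic representation of the fundamental group of a smooth algebraic variety over a $p$-adic field, with semisimple geometric monodromy. By theorems of Sen, Ohkubo and He, the Lie algebra of the inertia subgroup at a height-$1$ prime of an integral model is the rational hull of the Sen operators. We determine this hull. In the adjoint representation it is an ideal of a parabolic subalgebra, and its derived algebra is the orthogonal complement of the rational stabilizer of the Hodge--Tate filtration. This is a counterpart in characteristic $0$ of Crew's parabolicity conjecture. It follows from an Ax--Schanuel theorem for geometric Sen operators, for which we show that the $p$-adic Riemann--Hilbert correspondence preserves adjoint geometric monodromy groups. As an application, an abelian variety with full symplectic monodromy is determined up to geometric isogeny by the action of a single inertia subgroup on its $p$-adic Tate module.
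\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\begin{mypara}
Let $E$ be a complete discrete valuation field extension of $\Qp$, and let $C$ be the completion of its algebraic closure. When the residue field is perfect, Sen \cite{Sen73,Sen80} attached to a $p$-adic representation $V$ of the Galois group of $E$ an operator on $C\otimes V$. He proved that the Lie algebra of the image of inertia is the \emph{hull} of this operator, that is, the smallest $\Qp$-subspace of $\End(V)$ whose $C$-span contains it. For an imperfect residue field, Brinon \cite{Bri03} found further operators, now called geometric, and Ohkubo \cite{Ohk14} extended Sen's theorem. He \cite{He22} made these operators canonical and globalized them, and so described the inertia subgroups at the height-$1$ primes of a model of a $p$-adic variety.

These results reduce the computation of inertia to a question of linear independence over $\Qp$ for the entries of the Sen operators. They do not say which Lie algebras occur. For a one-parameter family of abelian varieties of dimension $g$, for instance, there are only two Sen operators, while the monodromy group may have dimension $2g^2+g+1$. In this article we answer the question for representations of the fundamental group of an \emph{algebraic} variety with semisimple geometric monodromy. The answer is uniform in the model and in the prime.
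\end{mypara}

\begin{mypara}\label{para:setup}
Let $K$ be a finite extension of $\Qp$, and let $X$ be a smooth geometrically connected variety over $K$ of dimension $d\geq 1$, with function field $F$. Let $G$ be a connected adjoint semisimple group over $\Qp$ with Lie algebra $\fg$. We consider a continuous homomorphism
\begin{align}\label{eq:rho}
\rho:\pi_1(X)\longrightarrow G(\Qp)\quad\text{such that $\rho(\pi_1(X_{\overline K}))$ is Zariski dense in $G$.}
\end{align}
Every $p$-adic representation of $\pi_1(X)$ yields such a homomorphism on a finite \'etale cover of $X$, through the action on its geometric monodromy Lie algebra modulo the radical. We do not assume that $\rho$ comes from geometry.

A \emph{place} of $F$ is a complete discrete valuation field extension $E$ of $K$, with residue field finitely generated over $\mathbb F_p$, together with a $K$-embedding $F\to E$. Its \emph{rank} $e\leq d$ is the rank of the map $E\otimes_F\Omega^1_{F/K}\to\widehat\Omega^1_{\cO_E}[1/p]$. The completion of $F$ at a height-$1$ prime above $p$ of any normal model of finite type over $\cO_K$ is a place of rank $d$. Places of smaller rank arise from Zariski dense analytic subvarieties.

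Let $I_E\subseteq G_E$ be the inertia and Galois groups of a place $E$, and put $\fg_C=C\otimes\fg$. We denote by $\Phi^\geo\subseteq\fg_C$ the space of geometric Sen operators of $\rho|_{G_E}$, and by $\varphi\in\fg_C$ a lifting of the arithmetic Sen operator. It follows from a theorem of Petrov \cite{Pet23} that $\ad\varphi$ is semisimple with integral eigenvalues (cf.\ \ref{para:grading}). Let $\fg_i$ be its eigenspace for the eigenvalue $i$. We put
\begin{align}\label{eq:players}
\fp=\bigoplus_{i\geq0}\fg_i,\qquad \fn=\bigoplus_{i\geq 1}\fg_i,\qquad \fh=\Lie(\rho(I_E)),\qquad \fs=\text{the hull of }\Phi^\geo.
\end{align}
The parabolic subalgebra $\fp$ is the stabilizer of the Hodge--Tate filtration. The space $\Phi^\geo$ lies in $\fg_1$ and has dimension at most $e$. Our first result shows that its hull is nevertheless very large.
\end{mypara}

\begin{mythm}[cf.\ \ref{thm:as}]\label{thm:as-intro}
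Let $E$ be a place of rank $e$.
\begin{enumerate}
\item We have $\fg_i\subseteq \fs_C$ for every $i\geq2$.
\item The subspace $\fs_C\cap\fg_1$ has codimension at most $d-e$ in $\fg_1$.
\end{enumerate}
In particular, if $e=d$, then $\fs$ is the hull of $\fn$.
\end{mythm}

The bound in (2) can be attained with $e<d$ (cf.\ \ref{rem:sharp}). For $e=d$, we deduce the structure of inertia.

\begin{mythm}[cf.\ \ref{thm:parabolic}]\label{thm:parabolic-intro}
Let $E$ be a place of rank $d$.
\begin{enumerate}
\item The normalizer of $\fh$ in $\fg$ is a parabolic subalgebra $\fq$, and $\fh$ is the smallest ideal of $\fq$ whose $C$-span contains $\varphi$.
\item We have $[\fh,\fh]=\fs=(\fg\cap\fp)^\perp$, where $\perp$ refers to the Killing form.
\item The algebra $\fs$ contains the nilradical $\fu$ of $\fq$, and $\fs/\fu$ is the sum of the simple ideals of $\fq/\fu$ in which $\varphi$ has a nonzero component.
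\end{enumerate}
\end{mythm}

Thus $\fs$ lies in one of finitely many conjugacy classes as the model and the prime vary. If $G$ is $\Qp$-simple and anisotropic and $\varphi\neq0$, then the image of inertia is open at every place of rank $d$. We also determine the Zariski closure of the Hodge--Tate period at such a place (cf.\ \ref{cor:period}).

Although $\fh$ may be much smaller than $\fg$, it remembers the global representation.

\begin{mythm}[cf.\ \ref{thm:ff}, \ref{thm:rigid}]\label{thm:ff-intro}
Let $E$ be a place of rank $d$. Assume that no simple ideal of $\fg$ has all its Hodge--Tate weights equal to $0$. Then the restriction functor from algebraic representations of $G$ to representations of $I_E$ is fully faithful.
\end{mythm}

We say that an abelian variety $A$ over $F$ has \emph{full monodromy} if the image of the absolute Galois group of $F\overline K$ is Zariski dense in the symplectic group of $V_pA$, for some polarization.

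\begin{mycor}[cf.\ \ref{cor:ab-inertia}, \ref{cor:isogeny}]\label{cor:ab-intro}
Let $A$ and $B$ be abelian varieties over $F$ with full monodromy, and let $E$ be a place of rank $d$.
\begin{enumerate}
\item Let $M\subseteq V_pA$ be the largest subspace on which an open subgroup of $I_E$ acts by the cyclotomic character. The Lie algebra of the image of $I_E$ consists of all the elements of $\mathfrak{gsp}(V_pA)$ that act on $M$ by their multiplier. In particular, this image is open in $\mathrm{GSp}(V_pA)$ if $A$ has good reduction of $p$-rank $0$ over $E$.
\item If $V_pA$ and $V_pB$ are isomorphic as representations of an open subgroup of $I_E$, then $A$ and $B$ are isogenous over $\overline F$.
\end{enumerate}
\end{mycor}

\begin{mypara}
Let us compare with earlier work. The Galois groups at generic points of $p$-adic period domains were computed, under a Hodge--Newton irreducibility condition, by Chen \cite{Che14} and Gleason--Lim--Xu \cite{GLX22}. The loci where these groups drop are studied by Howe--Klevdal \cite{HK26}. Generic points of period domains correspond to \'etale period maps, whereas here $X$ may be a curve and the flag variety may have any dimension. Over $\mathbb C$, the analogue of \ref{thm:parabolic-intro} is the theorem of Deligne and Andr\'e \cite{And92} that the generic Mumford--Tate group contains the connected monodromy group; no parabolic subgroup appears there. In characteristic $p$, the analogues of \ref{thm:parabolic-intro} and \ref{thm:ff-intro} are Crew's parabolicity conjecture, proved by D'Addezio \cite{DAd23}, and Tsuzuki's minimal slope theorem \cite{Tsu23}. We use neither of these two results. Our places may specialize to a closed point of a given model, where the reduction is constant.
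\end{mypara}

\begin{mypara}
The proof of \ref{thm:as-intro} passes to the de Rham side, where the geometric Sen operators become the Kodaira--Spencer map. We show that the period map along $E$ stays in one orbit of an algebraic group attached to $\fs$. We then use the method of Ax \cite{Ax71}, in the form given for connections by Bl\'azquez-Sanz--Casale--Freitag--Nagloo \cite{BCFN21}, to show that this orbit is large. The idea of bounding a $p$-adic period map from below by global monodromy is taken from Lawrence--Venkatesh \cite{LV20}, and the special role of the degrees $i\geq 2$ was observed over $\mathbb C$ by Baldi--Klingler--Ullmo \cite{BKU24}.

This method sees the differential Galois group of the connection, while \eqref{eq:rho} concerns \'etale monodromy. For local systems of geometric origin, the two are compared through singular cohomology. In general we need the following result, which for local systems over number fields is predicted by \cite[Conjecture 1.4]{DLLZa}.
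\end{mypara}

\begin{mythm}[cf.\ \ref{thm:monodromy}]\label{thm:monodromy-intro}
The algebraic $G$-connection attached to $\rho$ by the $p$-adic Riemann--Hilbert correspondence has differential Galois group $G$ over $X_{\overline K}$.
\end{mythm}

Our results have two limits. They say nothing about the radical of the geometric monodromy group, and nothing about closed points of $X$, where the image of inertia can be abelian.

\begin{mypara}
In section \ref{sec:review} we recall the Sen operators and compute them for de Rham representations. We prove \ref{thm:monodromy-intro} in section \ref{sec:monodromy} and \ref{thm:as-intro} in section \ref{sec:as}. Section \ref{sec:parabolic} contains the Lie theory leading to \ref{thm:parabolic-intro}, and the last section \ref{sec:app} contains the applications.
\end{mypara}

\section{Notation and Conventions}

\begin{mypara}\label{para:hull}
Unadorned tensor products of vector spaces are over $\Qp$. Let $V$ be a finite-dimensional $\Qp$-space and $C$ an algebraically closed extension of $\Qp$. The \emph{hull} of a subset $\Phi\subseteq V_C=C\otimes V$ is the smallest subspace $V'\subseteq V$ with $\Phi\subseteq V'_C$. Since the fixed field of the abstract group $\Aut(C/\Qp)$ is $\Qp$, the space $V'_C$ is spanned by the conjugates of $\Phi$ under this group.
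\end{mypara}

\begin{mypara}\label{para:algebraic}
A subalgebra of a semisimple Lie algebra over a field of characteristic $0$ is \emph{algebraic} if it is the Lie algebra of an algebraic subgroup of the adjoint group. This property can be checked after any field extension. We use the following standard facts (cf.\ \cite[\S7]{Bor91} for the first two).
\begin{enumerate}
\item A subalgebra generated by nilpotent elements is algebraic.
\item A subalgebra has the same derived algebra as the smallest algebraic subalgebra containing it.
\item The kernel of the restriction of the Killing form to an algebraic subalgebra is the Lie algebra of the unipotent radical. Indeed, the latter lies in the kernel, and the trace form of a faithful representation of a Levi subgroup is non-degenerate.
\end{enumerate}
By the \emph{nilradical} of a parabolic subalgebra we mean its orthogonal complement, which is the Lie algebra of the unipotent radical.
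\end{mypara}

\begin{mypara}
We keep the notation $K,X,F,d,G,\fg,\rho$ of \ref{para:setup}, and we put $k=\overline K$. We denote by $\Rep(G)$ the category of finite-dimensional algebraic representations of $G$ over $\Qp$, whose objects we view as local systems on $X$ through $\rho$. Since $G$ is connected, the condition \eqref{eq:rho} is preserved if we replace $K$ by a finite extension, or $X$ by a dense open subset or by a geometrically connected finite \'etale cover.
\end{mypara}

\section{Brief Review on Sen Operators of de Rham Representations}\label{sec:review}

\begin{mypara}\label{para:sen}
Let $E$ be a complete discrete valuation field extension of $K$ whose residue field is finitely generated over $\mathbb F_p$. We fix an algebraic closure $\overline E\supseteq k$, with completion $C$. We choose $z_1,\dots,z_n\in\cO_E^\times$ lifting a separating transcendence basis of the residue field. The forms $\mathrm d\log z_i$ are a basis of $\widehat\Omega^1_{\cO_E}[1/p]$. Let $\partial_1,\dots,\partial_n$ be the dual derivations of $E$, extended to $\overline E$.

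We fix compatible systems of $p$-power roots of unity and of the $z_i$. The action of $G_E$ on them is given by the cyclotomic character $\chi$ and by Kummer cocycles $\xi_i:G_E\to\mathbb Z_p$. Let $E_\infty=E(\mu_{p^\infty})$, let $\Gamma$ be the Galois group of the extension of $E$ generated by all these roots, and let $\Delta\subseteq\Gamma$ be the kernel of $\chi$. The functions $\log\chi,\xi_1,\dots,\xi_n$ are local coordinates on $\Gamma$.

Let $V$ be a $p$-adic representation of $G_E$. Then $V_C$ descends to a semi-linear representation of $\Gamma$ over $E_\infty$ on which every element of $\Delta$ acts by the exponential of its infinitesimal action. The derivatives of the action along the $n+1$ coordinates define endomorphisms $\varphi_0,\dots,\varphi_n$ of $V_C$. By \cite[Theorem 1.3]{He22}, the spaces
\begin{align*}
\Phi(V)=\sum_{i\geq0}C\varphi_i\qquad\text{and}\qquad\Phi^\geo(V)=\sum_{i\geq1}C\varphi_i,
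\end{align*}
and the class of $\varphi_0$ modulo $\Phi^\geo(V)$, are independent of all choices, stable under the semi-linear adjoint action of $G_E$, and unchanged by finite extensions of $E$. We call any $\varphi\in\varphi_0+\Phi^\geo(V)$ a lifting of the arithmetic Sen operator. Every $\theta\in\Phi^\geo(V)$ is nilpotent and satisfies $[\varphi,\theta]=\theta$. These operators are functorial in $V$, and they satisfy the Leibniz rule for tensor products and duals.
\end{mypara}

\begin{mythm}[{\cite[Theorem 11]{Sen80}, \cite[3.1]{Ohk14}}]\label{thm:sen}
The Lie algebra of the image of $I_E$ in $\mathrm{GL}(V)$ is the hull of $\Phi(V)$.
\end{mythm}

\begin{mylem}\label{lem:constants}
An element of $\overline E$ killed by $\partial_1,\dots,\partial_n$ lies in $k$.
\end{mylem}
\begin{proof}
Let $E_0$ be the closure of $\Qp(z_1,\dots,z_n)$ in $E$. The extension $E/E_0$ is finite, and the coefficients of the minimal polynomial over $E_0$ of a constant are constants. It thus suffices to show that any $f\in\cO_{E_0}$ killed by the $\partial_i$ lies in $\mathbb Z_p$.

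Let $\sigma$ be the endomorphism of $\cO_{E_0}$ with $\sigma(z_i)=z_i^p$. For any $m$ we can write uniquely $f=\sum_a\sigma^m(f_a)z^a$, where $a$ runs through $\{0,\dots,p^m-1\}^n$. Then $(a_i+p^m\partial_i)f_a=0$ for all $i$ and $a$. As $\partial_i$ has norm at most $1$, this forces $f_a=0$ for $a\neq0$. The reduction of $f$ is therefore a $p^m$-th power in $\mathbb F_p(z_1,\dots,z_n)$ for all $m$, so it lies in $\mathbb F_p$. We subtract an integer, divide by $p$ and repeat.
\end{proof}

\begin{mypara}\label{para:bdr}
Let $B_\dR$ be the de Rham period ring of $E$, with its filtration and its connection $\nabla$ (\cite{Bri06}, cf.\ \cite[\S3]{Ohk13}). Let $t$ be Fontaine's element, and let $Y_i$ be the class of $t^{-1}\log([z_i^\flat]/z_i)$ in $\gr^0B_\dR$. We have $\gr^jB_\dR=t^jC[Y_1,\dots,Y_n]$, and
\begin{align}\label{eq:Y}
g(Y_i)=\chi(g)^{-1}(Y_i+\xi_i(g))\quad(g\in G_E),\qquad\gr\nabla_{\partial_i}=-t^{-1}\frac{\partial}{\partial Y_i}.
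\end{align}
Put $D_E(V)=(B_\dR\otimes V)^{G_E}$. A subrepresentation of a de Rham representation is de Rham. On de Rham representations, $D_E$ is an exact tensor functor to filtered $E$-spaces with connection, and $B_\dR\otimes_ED_E(V)\to B_\dR\otimes V$ is a filtered isomorphism. We pass to graded objects and set $t=1$ and $Y_i=0$. This gives an isomorphism
\begin{align}\label{eq:w}
w:C\otimes_E\gr D_E(V)\stackrel{\sim}{\longrightarrow}V_C,
\end{align}
functorial in $V$ and compatible with tensor products.
\end{mypara}

The following computation is well known.

\begin{myprop}\label{prop:sen-dr}
Let $V$ be a de Rham representation. Under \eqref{eq:w}, the operator $\varphi_0$ acts on $\gr^jD_E(V)$ by $-j$, and $\varphi_i$ corresponds to $\theta_i=\gr\nabla_{\partial_i}:\gr^jD_E(V)\to\gr^{j-1}D_E(V)$ for $1\leq i\leq n$.
\end{myprop}
\begin{proof}
Write $\delta\in\gr^jD_E(V)$ as $t^jf_\delta(Y)$ with $f_\delta\in V_C[Y_1,\dots,Y_n]$, so that $w(\delta)=f_\delta(0)$. By \eqref{eq:Y}, we have $f_{\theta_i\delta}=-\partial f_\delta/\partial Y_i$. The equality $g\delta=\delta$, evaluated at $Y=-\xi(g)$, and Taylor's formula give
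\begin{align*}
g(w(\delta))=\chi(g)^{-j}f_\delta(-\xi(g))=\chi(g)^{-j}\,w\Big(\exp\Big(\sum_i\xi_i(g)\theta_i\Big)\delta\Big).
\end{align*}
Hence $w(E_\infty\otimes_E\gr D_E(V))$ is a descent of $V_C$ of the kind used in \ref{para:sen}. We conclude by differentiating this formula.
\end{proof}

\section{Monodromy in the $p$-adic Riemann--Hilbert Correspondence}\label{sec:monodromy}

\begin{mypara}\label{para:D}
Petrov \cite[Theorem 1]{Pet23} proved that a geometrically irreducible $\overline{\mathbb Q}_p$-local system on $X$ becomes de Rham after a twist by a character of $G_K$. Each simple ideal $\fg'$ of $\overline{\mathbb Q}_p\otimes\fg$ is such a local system by \eqref{eq:rho}. So $\End(\fg')$ is de Rham, and so is $\fg'\subseteq\End(\fg')$. Since $\fg$ is a faithful representation of $G$, every $V\in\Rep(G)$ has de Rham stalks. By Liu--Zhu \cite[Theorem 3.9]{LZ17}, it is a de Rham local system in the sense of Scholze \cite{Sch13}. By \cite[Theorem 1.1, \S4.1]{DLLZa}, the associated filtered connection is canonically algebraic. We obtain an exact tensor functor
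\begin{align*}
V\longmapsto(D(V),\nabla,\Fil^\bullet)
\end{align*}
from $\Rep(G)$ to filtered vector bundles on $X$ with an integrable connection satisfying Griffiths transversality, compatible with pullback in $X$. We put $\cG=D(\fg)$. It is a bundle of Lie algebras which acts on every $D(V)$.

A place $E$ defines a point of the analytification of $X$. The period rings are functorial by construction, so the comparison isomorphism for $V$ can be pulled back to this point. Hence $V|_{G_E}$ is de Rham, and
\begin{align}\label{eq:pullback}
D_E(V)=E\otimes_{\cO_X}D(V),
\end{align}
compatibly with filtrations, connections and tensor products.
\end{mypara}

\begin{myprop}\label{prop:no-line}
Let $V\in\Rep(G)$ with $V^G=0$. Then the fibre of $D(V)$ at the generic point of $X_k$ contains no $\nabla$-stable line.
\end{myprop}
\begin{proof}
Assume that it does. After enlarging $K$ and shrinking $X$, we may assume that $X$ is affine and that $D(V)$ has a $\nabla$-stable line subbundle $N$. By the Lefschetz theorem \cite[II.5.1]{GM88}, a general curve section of $X_k$ surjects onto $\pi_1(X_k)$. So we may assume that $X$ is a curve. Passing to a finite \'etale cover, we may also assume that $\pi_1(X)$ acts trivially modulo $p^2$ on a lattice of $V$. The logarithm of the geometric monodromy at a point at infinity is conjugate to its multiple by $\chi(g)$ for all $g$ in an open subgroup of $G_K$. Thus this monodromy is unipotent.

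Let $\overline X$ be the smooth compactification of $X$ with its natural log structure, and let $\mu$ be the projection from its pro-Kummer \'etale site to its analytic site. By \cite[Theorems 3.2.7, 3.2.12]{DLLZa}, the sheaf
\begin{align*}
\overline D=\mu_*(V\otimes\cO\mathbb B_{\dR,\log})
\end{align*}
is a vector bundle on $\overline X$ extending $D(V)$. It is filtered by the subbundles $\mu_*(V\otimes\Fil^j\cO\mathbb B_{\dR,\log})$, and it has a logarithmic connection with nilpotent residues. Let $\overline N\subseteq\overline D$ be the line subbundle extending $N$. It is stable under the logarithmic connection, with residues $0$, so it has degree $0$.

Let $j$ be the largest integer with $\overline N\subseteq\Fil^j\overline D$. The composition
\begin{align*}
\overline N\longrightarrow\gr^j\overline D\subseteq\mu_*(V\otimes\gr^j\cO\mathbb B_{\dR,\log})
\end{align*}
is nonzero. Its image is killed by $\gr\nabla$, since $\overline N$ is $\nabla$-stable. By the Poincar\'e lemma \cite[Corollary 2.4.2]{DLLZa}, we obtain a nonzero $\widehat\cO$-linear map
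\begin{align}\label{eq:line}
\overline N\otimes_{\cO}\widehat\cO\longrightarrow V\otimes\widehat\cO(j).
\end{align}

Let $\widetilde X$ be the limit of the pointed connected finite Kummer \'etale covers of $\overline X_{\Cp}$. It is a covering with group $\pi_1(X_k)$ on which $V$ is constant. We use two facts.
\begin{enumerate}
\item We have $H^0(\widetilde X,\widehat\cO)=\Cp$. Indeed, by the primitive comparison theorem in degree $0$ (\cite[Theorem 5.1]{Sch13}, \cite[Theorem 6.2.1]{DLLZb}), the global sections of $\cO^+/p^m$ on each finite layer are almost $\cO_{\Cp}/p^m$. We take the colimit over the layers and the limit over $m$.
\item A line bundle of degree $0$ on a smooth projective curve over $\Cp$ becomes a trivial $\widehat\cO$-module on a pro-finite \'etale cover (\cite{Wur23}, \cite{Heu24}; this goes back to Deninger--Werner and Faltings).
\end{enumerate}
So the source of \eqref{eq:line} is trivial on $\widetilde X$, and its sections form a $\Cp$-line. The image of this line is a line in $\Cp\otimes V$ stable under $\pi_1(X_k)$. It is stable under $G$ by \eqref{eq:rho}, and then fixed by $G$, as $G$ is semisimple. This contradicts $V^G=0$.
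\end{proof}

\begin{mythm}\label{thm:monodromy}
Let $\eta$ be the generic point of $X_k$ and let $V\in\Rep(G)$. Every $\nabla$-stable subspace of $D(V)_\eta$ is stable under $\cG_\eta$. In other words, the differential Galois group of $D$ over $X_k$ is $G_k$.
\end{mythm}
\begin{proof}
Let $N$ be a $\nabla$-stable subspace of dimension $r$. Write $\bigwedge^rV=V'\oplus V''$, where $G$ acts trivially on $V'$ and $(V'')^G=0$. By \ref{prop:no-line}, the line $\bigwedge^rN$ projects to zero in $D(V'')_\eta$. So it is killed by $\cG_\eta$, which implies that $N$ is stable under $\cG_\eta$. The last assertion follows from Chevalley's theorem that an algebraic subgroup of $G_k$ is the stabilizer of a line in some representation.
\end{proof}

\begin{mypara}\label{para:torsor}
Let $P\to X_k$ be the right $G_k$-torsor of tensor isomorphisms from $V\mapsto\cO\otimes V$ to $V\mapsto D(V)$. It is an irreducible variety. Its structure algebra is $D(\cO(G))$, where $G$ acts on $\cO(G)$ by left translation. The action of $\cG$ on this algebra is by vertical vector fields, which span the relative tangent bundle.

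The connections on the $D(V)$ define an integrable $G$-invariant horizontal distribution on $P$. Let $\omega\in\Omega^1_{P/k}\otimes\fg$ be its connection form. Its kernel is the horizontal distribution, it sends the vertical vector field defined by $y\in\fg$ to $y$, and it transforms by $\Ad(g^{-1})$ under right translation by $g$. For any vector fields $\alpha,\beta$, integrability gives
\begin{align}\label{eq:mc}
\alpha(\omega(\beta))-\beta(\omega(\alpha))-\omega([\alpha,\beta])+[\omega(\alpha),\omega(\beta)]=0.
\end{align}
This is an identity of differential forms, so it remains true on any subvariety of $P$.
\end{mypara}

\begin{mycor}\label{cor:no-invariant}
Let $Z\subseteq P$ be an irreducible closed subvariety dominating $X_k$, whose generic tangent space contains the horizontal distribution. Then $Z=P$.
\end{mycor}
\begin{proof}
The ideal of $Z$ in $D(\cO(G))_\eta$ is $\nabla$-stable. As $\cO(G)$ is a union of finite-dimensional representations, this ideal is stable under $\cG_\eta$ by \ref{thm:monodromy}. So the generic tangent space of $Z$ also contains all vertical vectors.
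\end{proof}

\section{An Ax--Schanuel Theorem for Geometric Sen Operators}\label{sec:as}

In this section we fix a place $E$ of rank $e$, and we use the notation of \ref{para:sen}.

\begin{mypara}\label{para:grading}
We embed $\fg$ in $\End(\fg)$ by $\ad$. By \ref{thm:sen}, the Sen operators of the representation $\fg$ lie in $\fh_C\subseteq\fg_C$. We put $\Phi^\geo=\Phi^\geo(\fg)$ and $\varphi=\varphi_0$. By \eqref{eq:pullback} and \ref{prop:sen-dr}, the map $w$ is an isomorphism of Lie algebras $C\otimes_E\gr\cG_E\to\fg_C$, which sends $C\otimes_E\gr^{-i}\cG_E$ to the eigenspace $\fg_i$ of $\ad\varphi$. This justifies the definitions \eqref{eq:players}, and shows that $\gr\cG_E$ is semisimple.

Let $T=\mathrm{Der}_K(F,E)$, an $E$-space of dimension $d$. For $\partial\in T$, the map $\gr\nabla_\partial$ is a derivation of degree $-1$ of $\gr\cG_E$, so it equals $\ad\kappa(\partial)$ for a unique $\kappa(\partial)$. This defines the $E$-linear Kodaira--Spencer map
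\begin{align*}
\kappa:T\longrightarrow\gr^{-1}\cG_E.
\end{align*}
The restrictions of $\partial_1,\dots,\partial_n$ to $F$ span a subspace of dimension $e$ of $T$, and $w(\kappa(\partial_i))=\varphi_i$.
\end{mypara}

\begin{mylem}\label{lem:s}
The hull $\fs$ of $\Phi^\geo$ is stable under $G_E$, is an ideal of $\fh$, and is an algebraic subalgebra of $\fg$.
\end{mylem}
\begin{proof}
As $\Phi^\geo$ is stable under the semi-linear action of $G_E$, its hull is stable under $\Ad\rho(G_E)$, hence under $\ad\fh$. It is contained in $\fh$ by \ref{thm:sen}. By \ref{para:hull}, $\fs_C$ is spanned by nilpotent elements, so \ref{para:algebraic}.(1) applies.
\end{proof}

Any other lifting of the arithmetic Sen operator has the form $\varphi+\theta=\exp(-\ad\theta)\varphi$ with $\theta\in\Phi^\geo$. This automorphism preserves $\fp$, $\fn$ and $\fs_C$. So our statements do not depend on the choice of $\varphi$.

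The next proposition is the core of the proof of the main theorem of \cite{BCFN21}. We include the argument, since we need its infinitesimal form. If $Z$ is a $k$-variety and $x\in Z(L)$ for a field $L\supseteq k$, we write $T_xZ=\mathrm{Der}_k(\cO_{Z,x},L)$. A $k$-derivation $\partial$ of $L$ defines a vector $\partial x\in T_xZ$.

\begin{myprop}\label{prop:ax}
Let $L$ be a field with derivations $\partial_1,\dots,\partial_n$ whose field of constants is $k$. Let $q\in P(L)$ be a point above the generic point of $X_k$ such that all $\partial_iq$ are horizontal, and let $Y\subseteq P$ be its Zariski closure over $k$. Then $\omega:T_qY\to L\otimes\fg$ is surjective.
\end{myprop}
\begin{proof}
Let $L_0=k(Y)\subseteq L$. Let $\mathscr K$ and $\fb$ be the kernel and the image of $\omega:\mathrm{Der}_k(L_0)\to L_0\otimes\fg$. We must show that $\fb=L_0\otimes\fg$.

Each $\partial_i|_{L_0}$ lies in $L\otimes_{L_0}\mathscr K$. Hence an element of $L_0$ killed by $\mathscr K$ lies in $k$. By \eqref{eq:mc}, we have $\alpha(\fb)\subseteq\fb$ for every $\alpha\in\mathscr K$. So the reduced echelon basis of $\fb$, with respect to a basis of $\fg$, is killed by $\mathscr K$. It follows that $\fb=L_0\otimes_k\fb_0$ for a subspace $\fb_0\subseteq k\otimes\fg$. Now every derivation of $L_0$ preserves $\fb$, and \eqref{eq:mc} shows that $\fb_0$ is a subalgebra.

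Assume that $\fb_0\neq k\otimes\fg$. Let $H\subseteq G_k$ be the smallest connected algebraic subgroup whose Lie algebra contains $\fb_0$. Since $\fg=[\fg,\fg]$, we have $H\neq G_k$ by \ref{para:algebraic}.(2). Let $Z$ be the closure of $Y\cdot H$. The map $Y\times H\to Z$ is generically smooth, so $\omega$ maps the generic tangent space of $Z$ into $\Lie H$. In particular $Z\neq P$.

This tangent space contains the vertical vectors defined by $\Lie H$, and it surjects onto the tangent space of $X_k$. Given a tangent vector of $X_k$, we can thus lift it to $Z$ and subtract a vertical vector tangent to $Z$ to make it horizontal. So the generic tangent space of $Z$ contains the horizontal distribution. This contradicts \ref{cor:no-invariant}.
\end{proof}

\begin{mythm}\label{thm:as}
We have $\fg_i\subseteq\fs_C$ for $i\geq2$, and $\dim_C\fg_1/(\fg_1\cap\fs_C)\leq d-e$. If $e=d$, then $\fs$ is the hull of $\fn$.
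\end{mythm}
\begin{proof}
By \ref{lem:s}, $\fs$ is a de Rham representation of $G_E$. We put $\cS=D_E(\fs)$. It is a $\nabla$-stable subalgebra of $\cG_E$ with the induced filtration. It is algebraic, since the pair $\cS\subseteq\cG_E$ becomes isomorphic to $\fs\subseteq\fg$ over the fraction field of $B_\dR$. The map $w$ identifies $C\otimes_E\gr\cS$ with $\fs_C$, which contains the $\varphi_i$ for $i\geq1$. Therefore
\begin{align}\label{eq:ks}
\kappa(\partial_i)\in\gr^{-1}\cS\qquad(1\leq i\leq n).
\end{align}

\emph{Step 1: a horizontal frame.} By \ref{lem:constants}, the differential field $Ek\subseteq\overline E$ has field of constants $k$. The fibre of $P$ at the point $\Spec(Ek)\to X_k$ is the spectrum of a finitely generated $Ek$-algebra, to which the connection extends the $\partial_i$. Its quotient by a maximal differential ideal is a domain, whose fraction field $L$ still has field of constants $k$ (\cite[Lemma 1.17, Appendix D]{vdPS03}). We obtain a point $q\in P(L)$ as in \ref{prop:ax}.

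The point $q$ defines an isomorphism of Lie algebras $q:L\otimes\fg\to\cG_L$ which carries $\partial_i\otimes1$ to $\nabla_{\partial_i}$. As $\cS$ is $\nabla$-stable, $q^{-1}(\cS_L)$ is defined over $k$. Being algebraic, it is equal to $L\otimes_k\Lie S$ for a connected algebraic subgroup $S\subseteq G_k$.

\emph{Step 2: the period map.} Let $\mathrm{Fl}$ be the variety of filtrations of the vector space $k\otimes\fg$ with the same dimensions as $\Fil^\bullet\cG$. Let $\pi:P\to\mathrm{Fl}$ be the map which pulls back $\Fil^\bullet\cG$ by a frame, and put $f=\pi(q)$. Through $q$, we identify $T_f\mathrm{Fl}$ with $\End(\cG_L)/\Fil^0$. The map
\begin{align*}
\ad:\cG_L/\Fil^0\cG_L\longrightarrow\End(\cG_L)/\Fil^0
\end{align*}
is injective, because $\gr\cG_L$ has trivial centre. We regard it as an inclusion. If $v\in T_qP$ has image $\overline v\in L\otimes_ET$, then
\begin{align}\label{eq:dpi}
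\mathrm d\pi(v)=\kappa(\overline v)-q(\omega(v))\quad\text{in }\cG_L/\Fil^0\cG_L.
\end{align}
Indeed, for horizontal $v$ this is the definition of $\kappa$, and for vertical $v$ it follows from the equality $\pi(qg)=g^{-1}\pi(q)$.

\emph{Step 3: the period lies in an orbit of $S$ defined over $k$.} Let $Z\subseteq\mathrm{Fl}$ be the Zariski closure over $k$ of $S\cdot f$. It is an irreducible $S$-variety. By Rosenlicht's theorem \cite[Theorem 2]{Ros56}, there is a dense $S$-stable open subset $Z^\circ\subseteq Z$ and a surjective morphism $u:Z^\circ\to Z'$ whose fibres are the $S$-orbits. By the definition of $Z$, the point $f$ lies in $Z^\circ$, and $u(f)$ lies above the generic point of $Z'$.

By \eqref{eq:dpi} and \eqref{eq:ks}, the vector $\partial_if=\mathrm d\pi(\partial_iq)=\kappa(\partial_i)$ is tangent to the $S$-orbit of $f$. So $\partial_i(u(f))=0$ for every $i$. Thus the subfield $k(Z')\subseteq L$ consists of constants, and $Z'$ is a point. This means that $Z^\circ$ is a single orbit, and $T_fZ$ is the image of $\cS_L$ in $\cG_L/\Fil^0\cG_L$.

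\emph{Step 4: conclusion.} Let $Y$ be the Zariski closure of $q$. We have $\pi(Y)\subseteq Z$, so that $\mathrm d\pi(T_qY)\subseteq T_fZ$. By \ref{prop:ax}, every element of $\cG_L$ has the form $q(\omega(v))$ with $v\in T_qY$. Now \eqref{eq:dpi} shows that
\begin{align*}
\kappa:T\longrightarrow\cG_E/(\cS+\Fil^0\cG_E)
\end{align*}
is surjective, as this can be checked over $L$. Consequently $\gr^{-i}(\cG_E/\cS)=0$ for $i\geq2$. By \eqref{eq:ks}, the kernel of this map has dimension at least $e$, so that $\dim_E\gr^{-1}(\cG_E/\cS)\leq d-e$. We obtain the first two assertions by applying $w$. If $e=d$, then $\Phi^\geo\subseteq\fn\subseteq\fs_C$, which gives the last one.
\end{proof}

\section{Parabolicity of Inertia}\label{sec:parabolic}

In this section, $E$ is a place of rank $d$.

\begin{mythm}\label{thm:parabolic}
Put $\fa=\fg\cap\fp$ and $\fq=\fs+\fa$.
\begin{enumerate}
\item We have $\fs=\fa^\perp$, and $\fq$ is a parabolic subalgebra of $\fg$ with nilradical $\fu=\fs\cap\fa$.
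\item The algebra $\fs$ is an ideal of $\fq$, and $\fs/\fu$ is the sum of the simple ideals of $\fq/\fu$ in which $\varphi$ has a nonzero component.
\item The algebra $\fh$ is the smallest ideal of $\fq$ whose $C$-span contains $\varphi$, and $[\fh,\fh]=\fs$.
\item The algebra $\fq$ is the normalizer of $\fs$, and also of $\fh$. If $Q\subseteq G$ is the parabolic subgroup with Lie algebra $\fq$, then $\rho(G_E)\subseteq Q(\Qp)$.
\end{enumerate}
\end{mythm}
\begin{proof}
(1) By \ref{thm:as}, $\fs$ is the hull of $\fn$. So an element of $\fg$ is orthogonal to $\fs$ if and only if it lies in $\fn^\perp=\fp$. This shows that $\fs^\perp=\fa$.

Both $\fs$ and $\fa$ are subalgebras, and a subalgebra preserves its orthogonal complement. Hence $[\fs,\fa]\subseteq\fs\cap\fa=\fu$. It follows that $\fq$ is a subalgebra, that $\fs$ is an ideal of it, and that $\fq^\perp=\fu$. The subalgebra $\fu=\fs\cap\fs^\perp$ consists of nilpotent elements, by \ref{lem:s} and \ref{para:algebraic}.(3). A subalgebra of a semisimple Lie algebra is parabolic as soon as its orthogonal complement is a subalgebra of nilpotent elements (\cite[VIII.\S10, Th\'eor\`eme 1]{Bou75}). This proves (1).

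An element of $G(\Qp)$ or of $\fg$ which normalizes $\fs$ also normalizes $\fs+\fs^\perp=\fq$. Since parabolic subgroups are self-normalizing, the normalizer of $\fs$ is $\fq$, and $\rho(G_E)\subseteq Q(\Qp)$ by \ref{lem:s}. In particular $\varphi\in\fh_C\subseteq\fq_C$.

(2) The ideal $\fs/\fu$ of the reductive algebra $\fq/\fu$ is the hull of the image of $\fn$, which is the sum of the eigenspaces of $\ad\varphi$ in $(\fq/\fu)_C$ with positive eigenvalues. This image lies in the $C$-span of the simple ideals in which $\varphi$ has a nonzero component. It meets the $C$-span of each of them, because $\ad\varphi$ is semisimple with trace $0$ on a simple ideal. The assertion follows.

(3) As $\fn\subseteq\fs_C$, the eigenvalues of $\ad\varphi$ on $(\fq/\fs)_C$ are $\leq0$. Their sum is $0$, since $\fq/\fs$ is reductive. So the image of $\varphi$ is central in $(\fq/\fs)_C$. By \ref{thm:sen}, $\fh/\fs$ is the hull of this image. Hence $[\fq,\fh]\subseteq\fs$, and $\fh$ is an ideal of $\fq$. Conversely, $[\fh,\fh]_C$ contains $[\varphi,\fn]=\fn$, so that $[\fh,\fh]=\fs$. Finally, if the $C$-span of an ideal of $\fq$ contains $\varphi$, then it contains $[\varphi,\fn]\supseteq\Phi^\geo$. Such an ideal contains $\fh$ by \ref{thm:sen}.

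(4) It remains to consider the normalizer of $\fh$. It contains $\fq$ by (3), and it normalizes $[\fh,\fh]=\fs$.
\end{proof}

\begin{mycor}\label{cor:period}
View $\fp$ as a $C$-point of the variety of parabolic subalgebras of its type. Its Zariski closure over $\overline E$, and also over $\overline{\mathbb Q}_p$, is the unique closed $Q$-orbit.
\end{mycor}
\begin{proof}
The algebra $\fq_C\cap\fp$ contains $\fu_C$, and its image in $(\fq/\fu)_C$ is the parabolic subalgebra defined by $\varphi$. So $Q_C\cdot\fp$ is projective. It is therefore the unique closed orbit, and it is defined over $\overline{\mathbb Q}_p$. In particular, it contains both Zariski closures.

The closure $Z$ of $\fp$ over $\overline E$ is defined over a finite extension $E'$ of $E$. The subalgebra $\fp$ is stable under the semi-linear action of $G_E$. So for $g\in G_{E'}$, the point $\Ad\rho(g)^{-1}\fp$ is the Galois conjugate of $\fp$ by $g$, and it lies in $Z$. Thus $Z$ contains the orbit of $\fp$ under the Zariski closure of $\rho(G_{E'})$, whose Lie algebra contains $\fs$. This orbit is dense in $Q_C\cdot\fp$, since $\fq=\fs+\fa$ and $\fa\subseteq\fp$.
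\end{proof}

\section{Application to Isomorphisms of Local Systems and to Isogenies}\label{sec:app}

In this section, $E$ is a place of rank $d$, except in \ref{rem:sharp}.

\begin{mypara}
We say that $\fg$ has \emph{no unramified factor} if $\varphi$ has a nonzero component in every simple ideal of the $\Qp$-algebra $\fg$. By \ref{prop:sen-dr}, this means that no simple ideal has all its Hodge--Tate weights equal to $0$. By \eqref{eq:pullback}, the condition does not depend on $E$.
\end{mypara}

\begin{mythm}\label{thm:ff}
Assume that $\fg$ has no unramified factor. Let $V$ be a finite-dimensional $\fg$-module over $\Qp$. Any vector $v\in V$ killed by $\varphi$ and by $\Phi^\geo$ is killed by $\fg$. In particular, the restriction functor from $\Rep(G)$ to representations of any open subgroup of $I_E$ is fully faithful.
\end{mythm}
\begin{proof}
The annihilator of $v$ in $\fg_C$ is defined over $\Qp$. So it contains $\fs_C$, and it contains $\fn$ by \ref{thm:as}. Let $V'$ be the $\fg$-module generated by $v$. By the Poincar\'e--Birkhoff--Witt theorem, $V'_C$ is generated by $v$ under $\bigoplus_{i\leq0}\fg_i$. Hence $\varphi$ acts semisimply on $V'_C$ with eigenvalues $\leq0$. Its trace is $0$, since $\fg=[\fg,\fg]$. So $\varphi$ acts by zero. The kernel of the action of $\fg$ on $V'$ is thus an ideal whose $C$-span contains $\varphi$, and it equals $\fg$ by assumption. The last assertion follows by taking $V=\Hom(V_1,V_2)$ and using \ref{thm:sen}.
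\end{proof}

For a $p$-adic representation $V$ of $\pi_1(X)$, we denote by $\fg(V)$ the Lie algebra of the Zariski closure of the image of $\pi_1(X_k)$. If it is semisimple, then on a finite \'etale cover of $X$ the adjoint action on $\fg(V)$ is a homomorphism of the type \eqref{eq:rho}. The preceding results apply to it, after a finite extension of $K$ and of $E$.

\begin{mythm}\label{thm:rigid}
Let $V_1$ and $V_2$ be $p$-adic representations of $\pi_1(X)$. For $i=1,2$, assume that $\fg(V_i)$ is semisimple, has no unramified factor and acts absolutely irreducibly on $V_i$. Then any isomorphism $v:V_1\to V_2$ which commutes with an open subgroup of $I_E$ commutes with an open subgroup of $\pi_1(X_k)$.
\end{mythm}
\begin{proof}
Put $V=V_1\oplus V_2$ and $\fg=\fg(V)$. This is a subalgebra of $\fg(V_1)\oplus\fg(V_2)$ which surjects onto both summands. So it is semisimple and has no unramified factor. The Lie algebra of the image of $\pi_1(X)$ normalizes $\fg$ and preserves $V_1$ and $V_2$. By Schur's lemma, it lies in $\fg\oplus\Qp\mathrm{id}_{V_1}\oplus\Qp\mathrm{id}_{V_2}$. The Sen operators of $\fg$ are the components in $\fg_C$ of those of $V$. Geometric Sen operators are commutators, so that $\Phi^\geo(V)=\Phi^\geo$. The operator $\varphi_0$ of $V$ is $\varphi+c_1\mathrm{id}_{V_1}+c_2\mathrm{id}_{V_2}$, where $c_i\dim V_i$ is its trace on $C\otimes V_i$.

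By \ref{thm:sen}, $v$ intertwines the Sen operators of $V_1$ and $V_2$. As it is an isomorphism, we get $c_1=c_2$. So $v\in\Hom(V_1,V_2)$ is killed by $\varphi$ and by $\Phi^\geo$, and we conclude by \ref{thm:ff}.
\end{proof}

\begin{mycor}\label{cor:ab-inertia}
Let $A$ be an abelian variety over $F$ with full monodromy, $V=V_pA$, and let $\nu:\mathfrak{gsp}(V)\to\Qp$ be the multiplier. Let $M\subseteq V$ be the largest subspace on which an open subgroup of $I_E$ acts by $\chi$. Then the Lie algebra of the image of $I_E$ in $\mathrm{GSp}(V)$ is
\begin{align}\label{eq:ab}
\fh_A=\{y\in\mathfrak{gsp}(V)\ |\ ym=\nu(y)m\text{ for all }m\in M\}.
\end{align}
\end{mycor}
\begin{proof}
We shrink $X$ so that $A$ extends to an abelian scheme, and we take $\fg=\mathfrak{sp}(V)$. The multiplier of the Galois action is $\chi$, so $\fh_A$ is contained in the right side of \eqref{eq:ab}, and $\nu(\fh_A)\neq0$. As in the proof of \ref{thm:rigid}, we have $\Phi^\geo(V)=\Phi^\geo$, so that $\fs\subseteq\fh_A$. It thus suffices to show that $\fs$ contains every $y\in\fg$ with $yM=0$.

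The operator $\varphi_0$ of $V$ has eigenvalues $0$ and $1$. Its eigenspace $V_+\subseteq V_C$ for the eigenvalue $1$ is Lagrangian, and $\fn$ is spanned by the maps $x\mapsto\langle v,x\rangle v$ with $v\in V_+$. Each Sen operator acts on $V_+$ by its multiplier. By \ref{thm:sen}, it follows that $V\cap V_+\subseteq M$.

The parabolic subalgebra $\fq$ of \ref{thm:parabolic} is the stabilizer of a flag of isotropic subspaces of $V$. Let $M'$ be the largest of them, with $M'=0$ if $\fq=\fg$. We claim that $M'\subseteq V_+$. Otherwise, a general $v\in V_+$ is not orthogonal to $M'$. As $\fn$ preserves $M'_C$, we get $V_+\subseteq M'_C$, and then $V_+=M'_C$ by dimension, which is absurd. Hence $M'\subseteq M$.

The annihilator of $M'$ in $\fg$ lies in $\fq$, and its image in $\fq/\fu$ is the ideal $\mathfrak{sp}(M'^\perp/M')$. If this ideal is nonzero, then $\varphi$ has a nonzero component in it, since the eigenvalues of $\varphi$ on $V_C$ are $\pm1/2$. By \ref{thm:parabolic}.(2), $\fs$ contains the annihilator of $M'$, and therefore that of $M$.
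\end{proof}

If $A$ has good reduction of $p$-rank $0$ over $E$, then $M=0$. Indeed, by Tate's full faithfulness theorem, a nonzero vector of $M$ would give a nonzero homomorphism from $\mu_{p^\infty}$ to the $p$-divisible group of $A$ over an extension of $\cO_E$, and such a homomorphism remains nonzero on the special fibre.

\begin{mycor}\label{cor:isogeny}
Let $A$ and $B$ be abelian varieties over $F$ with full monodromy. If $V_pA$ and $V_pB$ are isomorphic as representations of an open subgroup of $I_E$, then $A$ and $B$ are isogenous over $\overline F$.
\end{mycor}
\begin{proof}
We shrink $X$ so that $A$ and $B$ extend to abelian schemes. The algebra $\mathfrak{sp}(V_pA)$ is simple with a nonzero Hodge--Tate weight, and the same holds for $B$. By \ref{thm:rigid} and Schur's lemma, the space of homomorphisms $V_pA\to V_pB$ over some connected finite \'etale cover $X'$ of $X_k$ has dimension $1$. We choose an embedding $k\to\mathbb C$. The space of homomorphisms between the rational homology local systems of $A$ and $B$ over $X'(\mathbb C)$ also has dimension $1$. By the theorem of the fixed part, it is a Hodge structure of weight $0$, necessarily of type $(0,0)$. A multiple of a generator therefore comes from an isogeny over $X'_{\mathbb C}$ (\cite[4.1.2, 4.4.3]{Del71}). Homomorphisms of abelian varieties do not change under extension of algebraically closed fields, so this isogeny is defined over $\overline F$.
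\end{proof}

\begin{myrem}\label{rem:sharp}
The hypothesis on the rank cannot be dropped. The deformation space of an ordinary elliptic curve over the residue field of $K$ is a formal torus. Let $E$ be the completed residue field at the Gauss point $x$ of a small closed disc in its generic fibre, with radius in $|K^\times|$. Let $A$ and $B$ be the elliptic curves over $E$ defined by $x$ and by $a\cdot x$, for some $a\in\mathbb Z_p^\times$. Their $p$-divisible groups are isomorphic, and for all but countably many $a$ they are not geometrically isogenous. For such $a$, their $j$-invariants are algebraically independent over $K$, since otherwise \ref{cor:isogeny} would apply with $d=1$. So $E$ is a place of rank $1$ of a function field in two variables, with $\fg=\mathfrak{sl}_2\oplus\mathfrak{sl}_2$. The algebra $\fs$ lies in the graph of an isomorphism between the two factors. Hence $\fs_C\cap\fg_1$ has codimension exactly $1=d-e$ in $\fg_1$.
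\end{myrem}

\end{document}
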